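\documentclass[11pt,reqno]{amsart}
\usepackage[text={6.1in,9in},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem*{setting}{Setting and notation}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ph}{\varphi}
\newcommand{\epsi}{\varepsilon}

\begin{document}
\title{Null-cobordisms of polynomial size for arbitrary triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a null-cobordant triangulated PL $n$-manifold with $V$ simplices bounds a triangulated manifold with at most $V^{C(n)}$ simplices. Nothing is assumed about vertex degrees or links, and the result holds for both oriented and unoriented cobordism. This answers the question of Manin and Weinberger about the size of fillings of arbitrary triangulations, up to the value of the exponent. Various numbers in the construction are exponentially large, and we store them in mapping telescopes of polynomial size.
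\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
If a closed manifold is a boundary, how complicated must a filling be? Gromov \cite[\S$5\frac57$]{Gr} raised this question for several measures of complexity. For PL manifolds the most basic one is the number $V$ of top-dimensional simplices.

Costantino and Thurston \cite{CT} showed that a triangulated oriented $3$-manifold has a filling with $O(V^2)$ simplices. In all dimensions, fillings of size $O(V^{1+\epsi})$ exist if the local geometry is bounded. This is due to Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} in the smooth case, and to Manin and Weinberger \cite{MW} for triangulations with bounded vertex degrees. Without a local bound there are linear estimates for cobordisms that trivialize a map to the classifying space of an enlarged group, see \cite{Lim}, but these do not fill the manifold.

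For arbitrary triangulations, Manin and Weinberger \cite[\S1.1]{MW} note that the size of a filling has a computable bound. They leave the problem of estimating it open, and mention a program that might give a tower of exponentials. The difficulty lies in the links. These are spheres, but in high dimensions the cost of identifying them with the standard sphere has no computable bound.

\subsection{Main results and open questions}

\begin{thmA}\label{main}
For every $n$ there is a constant $C(n)$ with the following property. Let $M$ be a closed triangulated PL $n$-manifold with $V$ simplices of dimension $n$. If $M$ bounds a compact PL manifold, then it is the boundary of a triangulated PL manifold with at most $V^{C(n)}$ simplices. The same holds for oriented manifolds and oriented fillings.
\end{thmA}

We never identify a high-dimensional link with the standard sphere. We use only that the cone on it is a ball. Following a strategy from \cite{Gr,MW}, we replace the cells of the dual decomposition by smooth balls, in order of dimension. We do this only on stably parallelizable pieces of $M$, obtained by slicing a classifying map.

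The construction involves primitives of Pontryagin cocycles. Hadamard's inequality bounds these exponentially, and a telescope of $b$ maps of degree two realizes the number $2^b$ with $O(b)$ simplices. Komendarczyk, Koytcheff and Manin \cite[\S\S2.2, 6.1]{KKM} combine these two facts to determine the growth of Milnor invariants of thick links; see also \cite{FK}. Here they allow us to do surgery with exponentially large data at polynomial cost.

Surgery does not produce $4$-balls, so $3$-dimensional links need a separate argument.

\begin{thmA}\label{pachner}
There is a constant $C$ such that every simplicial triangulation of $S^3$ with $t$ tetrahedra is related to $\partial\Delta^4$ by at most $t^C$ Pachner moves.
\end{thmA}

The bounds of Mijatovi\'c \cite{Mi} and King \cite{Ki} have the form $\exp(O(t^2))$, which is too large for our purpose.

We have not tried to optimize $C(n)$, and we do not determine the best exponent. Several steps make abstract choices, so we also leave open whether a filling can be found in polynomial time.

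\begin{setting}
Fix $n$. A quantity is \emph{bounded} if it is at most $C$, \emph{small} if it is at most $V^C$, and \emph{moderate} if it is at most $\exp(V^C)$, where $C$ depends only on $n$. All dimensions are bounded. A simplicial complex is small if it has a small number of simplices. A chain, cochain or matrix is small or moderate if its entries are. A map of complexes is small if its Lipschitz constant in the simplexwise standard metrics is small. In each statement, the exponents in the conclusion depend on those in the hypothesis. We may perform a small number of constructions side by side, but we compose only a bounded number. The exception is the chains in \S\S\ref{S:three}--\ref{S:low}, whose members all obey one common bound.
\end{setting}

\subsection{Structure of the paper}
General tools are collected in \S\ref{S:tools}. We prove Theorem \ref{pachner} in \S\ref{S:three}, and use it in \S\ref{S:low} to remove large links in codimension at most four. Filling and surgery over telescopes are the subject of \S\ref{S:surgery}. In \S\ref{S:models} we bound Pontryagin classes and build small models of the classifying space. Theorem \ref{main} is proved in \S\ref{S:proof}.

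\section{Constructions of polynomial size}\label{S:tools}

\subsection{Linear algebra and cones}

\begin{lem}\label{linalg}
Let $A$ be a moderate integer matrix with a small number of rows and columns.
\begin{enumerate}[(a)]
\item If $Ax=y$ has a real solution, it has one with $\|x\|\le R\|y\|$, where $R$ is moderate.
\item $A$ can be brought to Smith normal form by moderate unimodular matrices.
\end{enumerate}
\end{lem}
Part (a) follows from Cramer's rule and Hadamard's inequality, as in \cite[\S6.1]{KKM}. Part (b) is proved in \cite{KB}.

We often use \emph{rounding}: if $z$ is an integral cochain and $z=c+\delta e$ over $\RR$, then $z-\delta\lfloor e\rfloor$ is integral and within bounded distance of $c$. For chains the same holds with a small distance.

\begin{lem}\label{cones}
Suppose two small triangulated manifolds are divided into subcomplexes which are PL balls, forming regular CW complexes with isomorphic face posets. Then they are joined by a small triangulated cobordism which is PL homeomorphic to a product.
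\end{lem}
\begin{proof}
Two corresponding cells, together with the product already built between their boundaries, form a PL sphere. Cone it off, and proceed by induction on dimension.
\end{proof}
We call such a cobordism a \emph{concordance}. For example, a manifold is concordant to each of its small subdivisions.

\subsection{Cocycles}
We identify integral $k$-cocycles with simplicial maps to the standard simplicial $K(\ZZ,k)$. The next two statements are variants of arguments in \cite{CDMW}.

\begin{lem}\label{bounded}
Let $c$ be an integral cocycle of positive degree on a complex $Z$. There is a triangulation of $Z\times[0,1]$ with at most $|Z|(2+\|c\|)^C$ simplices, equal to $Z$ on $Z\times0$, and an integral cocycle extending $c$ which is bounded on $Z\times1$. It is at most $C(1+\|c|_\sigma\|)$ on each $\sigma\times[0,1]$.
\end{lem}
\begin{proof}
Use an edgewise subdivision of order $1+\|c\|$ on $Z\times 1$ and extend by coning the prisms. Integrate the pullback of the Whitney form of $c$ over the simplices, and round relative to $Z\times0$.
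\end{proof}

If a map has a homotopy fiber with finite homotopy groups, it can be replaced by a minimal Kan fibration. Each simplex of the base then has finitely many lifts.

\begin{cor}\label{sphere}
Let $m\ge3$ be odd and let $Z$ be a small complex with $H^{m-1}(Z;\ZZ)=0$. Let $f:Z\to S^m$ be simplicial and null-homotopic. If the pullback of the fundamental cocycle has a small primitive, then $f$ has a small null-homotopy.
\end{cor}
\begin{proof}
Replace $S^m\to K(\ZZ,m)$ by a minimal fibration with total space $\mathcal S$. After rounding, the primitive gives an extension of the cocycle over the cone $CZ$. Its homotopy class rel $Z$ is unique, so it lifts to $\mathcal S$. Lift the homotopy of Lemma \ref{bounded} too. Its restriction to $Z\times[0,1]\cup CZ\times1$ is a null-homotopy of $f$ inside a fixed finite subcomplex of $\mathcal S$. Compose with a fixed PL map from this subcomplex back to $S^m$.
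\end{proof}

\subsection{Smooth manifolds}
A compact Riemannian manifold, with a product metric near its faces and corners, is \emph{small} if its volume, inverse injectivity radius, inverse collar width and curvature are small. A smooth map is small if its derivatives are. Here derivatives, including those of the curvature, are taken up to a large fixed order. A small diffeomorphism must have a small inverse. A small embedding must be a small diffeomorphism onto an image with small inverse normal injectivity radius. A vector bundle is small if it is given by a small map to a fixed Grassmannian.

We use the following standard facts, in the form that keeps track of polynomial bounds.
\begin{enumerate}[(S1)]
\item Gluing, taking products, collars and tubular neighborhoods, attaching handles, and rounding or introducing corners preserve smallness. A small system of small manifolds glued along faces has a compatible small triangulation, with bounded vertex degrees in each of them. To see this, rescale so that the geometry is uniformly bounded and work at unit scale.
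\item Small continuous maps can be smoothed and put in general position, and the resulting embeddings, transverse preimages and double point sets are small. One uses convolution, followed by Yomdin's quantitative Sard theorem \cite{YC} in place of Sard's theorem.
\item A small bundle over $Z\times[0,1]$ has a small isomorphism with the pullback of its restriction to $Z\times0$, given by parallel transport.
\item A small null-homotopic map from a round sphere to a fixed closed manifold with finite fundamental group has a small null-homotopy \cite{Ma}. By cellular approximation, the same holds for any small domain whose dimension is at most the connectivity of the target.
\end{enumerate}
Applied to Stiefel manifolds, (S3) and (S4) turn a small stable framing of a bundle into a small framing. This works in the stable range, and also over a round sphere whenever the obstruction vanishes.

\section{Triangulations of the 3-sphere}\label{S:three}

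In this section, small means polynomial in $t$. We find a normal sphere of exponential weight and make it into a subcomplex through $O(t)$ small changes of cell structure.

\subsection{A normal sphere}
Let $T$ be a one-vertex triangulation of $S^3$, in the generalized sense, with $t$ tetrahedra. By the theorem of Rubinstein and Thompson, it contains a normal sphere other than the vertex link, or an almost normal sphere with one octagon \cite[\S5]{JR}. We count this type of octagon among the normal discs.

This sphere omits some triangle type. Write its coordinate vector as a positive combination of extreme solutions of the matching equations. One of these has positive Euler characteristic, and its primitive integral multiple is a sphere $S$ which is not the vertex link. So $S$ contains a quadrilateral or an octagon. It has $2^{O(t)}$ discs by Hadamard's inequality, and
\begin{equation}\label{vertex}
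\text{every solution using only the disc types of $S$ is a multiple of $S$.}
\end{equation}

The discs of one type form a linearly ordered \emph{stack}. The \emph{depth} of a disc is its distance from the nearer end of its stack. For $g\ge0$, let $N_g\subset S$ be the union of the closed discs of depth at most $g$. A \emph{$g$-region} is a component of $S\setminus N_g$.

Co-orient $S$, and write $x+s$ for the point obtained by moving $s$ sheets from $x$ in the direction of the co-orientation at $x$. If $x\notin N_g$ and $|s|\le g$, then $x+s$ is defined and lies outside $N_{g-|s|}$. The shifts by $\pm1$ are defined outside $N_0$. Since $S$ separates, even shifts preserve co-orientation and orientation, and odd shifts reverse them.

The next proof uses the exchange argument of Jaco and Tollefson \cite{JT}.

\begin{lem}\label{discs}
Every $g$-region is an open disc.
\end{lem}
\begin{proof}
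Give each normal disc area one, in a shift-invariant way. We show that a simple closed curve $c\subset S\setminus N_g$ bounds a disc in $S\setminus N_g$ with less than half the total area.

First let $g=0$. The curves $c$ and $c+1$ are disjoint. Otherwise there would be a properly embedded M\"obius band in a ball bounded by $S$, and hence a projective plane in $S^3$. So they bound disjoint discs $A,A'\subset S$, with an annulus $B$ between them. If the shift took the $A$-side of $c$ to the $B$-side of $c+1$, then $B$ would close up to a normal torus, contradicting \eqref{vertex}.

We may therefore replace $A'$ by a copy of $A$ pushed slightly to the positive side, obtaining a normal sphere $F$. By \eqref{vertex} and the Euler characteristic, $F$ has the same coordinates as $S$. So there is a homeomorphism $\theta:F\to S$ preserving disc types and their order. On the connected set $B$ it is a shift by a constant $k$. Points $y\in c$ and $y+1$ are adjacent in both surfaces, so $\theta$ moves them equally far in the same direction. Their co-orientations are opposite, so $k=-k=0$. Thus $\theta$ is the identity on $B\cup A$ and takes the pushed copy of $A$ to $A'$. This means that $A+1$ is defined and equals $A'$. In particular $A$ has less than half the area.

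The same argument applies on the negative side, and it selects the same disc because of the area condition. So $A$ avoids $N_0$.

For $g>0$, the discs $A\pm1$ are the smaller discs bounded by $c\pm1$. They avoid $N_{g-1}$ by induction, so $A$ avoids $N_g$.
\end{proof}

Triangulate $S$ by the second barycentric subdivision of its cell structure. For a region $D$, let $\bar D$ be the closed disc left after removing the open derived neighborhood of $S\setminus D$. All paths in regions will be taken in the graph dual to the normal discs, so they lie in the interior of $\bar D$.

\subsection{Periodic paths}
A \emph{Brouwer homeomorphism} is an orientation-preserving homeomorphism $h$ of the plane without fixed points. A \emph{translation arc} is an arc $\alpha$ from a point $v$ to $hv$ with $\alpha\cap h\alpha=\{hv\}$. We use two classical facts \cite{Gu}. The \emph{trajectory} $\bigcup_i h^i\alpha$ of a translation arc is a simple path. An arc disjoint from its image under $h$ is disjoint from its image under every nonzero power of $h$.

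\begin{lem}\label{brouwer}
Let $\delta>0$ be even and $g\ge4\delta$. If a $g$-region $D$ meets $D+\delta$, there is a Brouwer homeomorphism $h$ of a plane containing $\bar D\cup(\bar D\pm\delta)$ such that $h^{\pm1}$ is the shift by $\pm\delta$ on $\bar D$.
\end{lem}
\begin{proof}
We use a device of Brown \cite{Br}. The connected set $(\bar D-\delta)\cup\bar D\cup(\bar D+\delta)$ lies in a closed disc $B$ inside a $3\delta$-region. Extend the shift on $B$ to an orientation-preserving homeomorphism of $S$. The component of the complement of its fixed set that contains $B$ is invariant, and its universal cover is a plane. Lift $B$, and take the lift of the homeomorphism which agrees with the shift on the connected set $(\bar D-\delta)\cup\bar D$.
\end{proof}

\begin{lem}\label{peel}
In the situation of Lemma \ref{brouwer}, suppose $\partial\bar D$ has $b$ edges. If $\alpha$ is an edge path which is a translation arc, and $\alpha\cup\dots\cup h^{m-1}\alpha$ lies in the interior of $\bar D$, then $m\le10b$.
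\end{lem}
\begin{proof}
A \emph{track} is a cross-cut $\Gamma$ of $\bar D$ contained in the trajectory of such an arc. Let $m(\Gamma)$ be the largest $m$ such that the $m$th image of its initial point is on $\Gamma$. Let $\Lambda$ be the disc to its left, and $\beta(\Gamma)\ge1$ the number of edges of $\partial\bar D$ in $\Lambda$. Trajectories are simple, so the given path extends to a track. We prove
\[m(\Gamma)\le10\beta(\Gamma)-4\]
by induction on the number of triangles in $\Lambda$. We may assume $m(\Gamma)>6$. Choose an edge $e$ in a middle period of $\Gamma$. Let $\tau$ be the triangle to its left, with third vertex $w$.

Suppose $w\notin\Gamma$. Replacing $e$ by the other two sides of $\tau$ gives a new translation arc. Making this replacement at every translate of $e$ on $\Gamma$ therefore gives a simple path in $\Lambda$ with the same endpoints. Cut it at its points on $\partial\bar D$ into $\Gamma_1,\dots,\Gamma_k$. Each is a track or a boundary edge, and a boundary edge satisfies the inequality with $\beta=1$.

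Suppose $w\in\Gamma$. Then one side of $\tau$ is a chord of $\Gamma$ that spans the remaining vertex of $\tau$. It spans at most one period. Otherwise its endpoints would interleave with those of its image under $h$ or $h^{-1}$, and these two edges of $\Lambda$ would cross. Shortcutting along the chord gives a new translation arc. The vertices of its trajectory lie on the old trajectory, in the same order. So if we follow it in both directions until it meets $\partial\bar D$, we get a track $\Gamma_1\subset\Lambda$. Put $k=1$.

In both cases the $\Gamma_j$ cut off discs in $\Lambda$ with disjoint interiors, none containing $\tau$. Hence
\[\sum\beta(\Gamma_j)\le\beta(\Gamma),\qquad m(\Gamma)\le\sum m(\Gamma_j)+2k.\]
This completes the induction if $k\ge2$ or $\beta(\Gamma_1)<\beta(\Gamma)$. Otherwise $\Gamma_1$ has the same endpoints as $\Gamma$. It then contains the same images of the initial point, so $m(\Gamma_1)=m(\Gamma)$.
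\end{proof}

Call a normal arc \emph{$r$-shallow} if it is a side of a disc of depth at most $r$. There are $O(t(r+1))$ such arcs. If a disc can be shifted by $s$, its $r$-shallow sides become $(r+|s|)$-shallow.

\begin{prop}\label{periods}
If $\delta>0$ is even and an arc $\gamma$ from $x$ to $x+\delta$ avoids $N_{m\delta}$, then $m=O(t)$.
\end{prop}
\begin{proof}
Fix $m\ge20$ and choose such an arc with $\delta$ least. Let $D$ be the $10\delta$-region containing it. We claim that $D$ is disjoint from $D+\delta'$ for all even $0<\delta'<\delta$.

If not, a path from $x$ to $x+\delta'$ avoids $N_{9\delta}$. Put $\delta_0=\gcd(\delta,\delta')$. One can go from $0$ to $\delta_0$ by steps $+\delta'$ and $-\delta$ while staying in $[0,2\delta]$. Concatenating shifts of our two paths gives a path from $x$ to $x+\delta_0$ avoiding $N_{7\delta}$. Hence the arcs $\gamma+i\delta_0$, for $0\le i\le\delta/\delta_0$, lie in a single $4\delta$-region. Apply Lemma \ref{brouwer} to this region and $\delta_0$. Since $\gamma$ meets $\gamma+\delta$, it meets $\gamma+\delta_0$. So a subarc of $\gamma$ joins some $y$ to $y+\delta_0$. This contradicts the choice of $\delta$ and proves the claim.

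Thus $D$ has $\delta/2$ disjoint translates, all of whose boundary arcs are $11\delta$-shallow. So $\partial\bar D$ has $O(t)$ edges. Now apply Lemma \ref{brouwer} to $D$ and $\delta$. A minimal subarc of $\gamma$ meeting its image is a translation arc, and its first $m-10$ images lie in the interior of $\bar D$. Lemma \ref{peel} finishes the proof.
\end{proof}

\begin{cor}\label{short}
The discs of a $g$-region $R$ have $O(t^2)$ sides which are $(2g+2)$-shallow.
\end{cor}
\begin{proof}
Consider the translates $R+s$ for even $|s|\le g$. If two of them meet, their indices differ by at least $g/O(t)$, by Proposition \ref{periods}. So each disc of $S$ lies in $O(t)$ of them. The sides in question translate to $(3g+2)$-shallow arcs, of which there are $O(t(g+1))$. Divide by the number of translates.
\end{proof}

\subsection{Proof of Theorem \ref{pachner}}
Call two triangulations \emph{related} if they are joined by a chain of small length whose consecutive members have small common subdivisions. A PL cell decomposition whose attaching maps have small total size is regarded as a triangulation via its second derived subdivision.

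A closed triangulated $3$-manifold is connected to any linear subdivision by a number of Pachner moves polynomial in the size of that subdivision \cite{KP}. Indeed, after two further derived subdivisions each subdivided simplex is shellable \cite{AB}, and the shellings give the moves. So it suffices to show that every triangulated sphere is related to $\partial\Delta^4$.

\subsubsection*{Making $S$ a subcomplex}
For $T$ and $S$ as above, we define cell decompositions $K_g$ of $S^3$. Thicken each $g$-region $R$ halfway to the neighboring sheet on each side. If $R+1$ is also a $g$-region, merge the two slabs. By Lemma \ref{discs} the resulting \emph{towers} are open $3$-cells.

A tower can end only at a region whose next translate contains or borders a disc of depth exactly $g$ or $g+1$. So there are $O(t)$ towers. Their complement is a subcomplex of the subdivision of $T$ by $O(t)$ normal discs, two in each sufficiently long stack. By Corollary \ref{short}, the side of a tower consists of $O(t^2)$ rectangles in faces of $T$. Its top and bottom are divided by $O(t^2)$ arcs into pieces, which are discs by the proof of Lemma \ref{discs}. Cutting the faces of $T$ at the ends of all these rectangles gives a small cell decomposition $K_g$.

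Now compare $K_g$ with $K_{2g+1}$. In each slab of a tower of $K_g$, the latter is determined by the $O(t^2)$ discs which lie in $N_{2g+1}$. This pattern changes at only $O(t)$ heights, where a disc enters or leaves $N_{2g+1}$. So a common refinement is obtained by subdividing each tower as a product of a small planar map and a small subdivision of an interval, and cutting the rest along a small number of normal discs. A triangulated disc can be drawn linearly in a convex polygon after a barycentric subdivision. Hence this refinement is combinatorially a small linear subdivision of each cell of either decomposition.

For some $g=2^{O(t)}$ we have $K_g=T$. So $T$ is related to $K_0$. There are only $O(t)$ regions for $g=0$. Hence $S$, and the surfaces halfway between its parallel sheets, are subcomplexes of a small subdivision of $K_0$.

\subsubsection*{Reducing the number of tetrahedra}
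We use Matveev's operations on spines \cite{Mat}. Connected sum of oriented triangulated spheres is well defined up to being related, since the ball used for the sum can be moved one tetrahedron at a time. We show that any generalized triangulation $T$ of $S^3$ with $t\ge1$ tetrahedra is related to a connected sum of triangulations with fewer than $t$ tetrahedra in total. The empty sum is $\partial\Delta^4$. Iterating at most $t$ times proves the theorem, since each round starts with at most $t$ tetrahedra.

If $T$ has several vertices, remove from its dual spine the open $2$-cell dual to an edge with distinct ends. The result is a spine of a punctured sphere. It has fewer than $t$ \emph{true vertices}, meaning points whose link is the complete graph on four vertices.

If $T$ has one vertex, pass to $K_0$, cut along $S$ and remove a neighborhood of the vertex. The polyhedron dual to the pieces of $T$ is a spine of the two resulting punctured spheres, and it is a small subcomplex. In each piece of a tetrahedron it is the cone on a graph. This graph is a circle between parallel discs, a theta graph next to a quadrilateral, and two loops joined by an edge next to an octagon. In the last case, stretch the cone point into a free edge. True vertices occur only in tetrahedra without quadrilaterals or octagons, so again there are fewer than $t$.

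In either case, collapse the spine as far as possible, and split the manifold along the discs dual to its one-dimensional part. This creates no true vertices, and leaves points and simple polyhedra. In each $2$-dimensional stratum take a curve parallel to each boundary component. The annulus lying over such a curve can be capped off in the complementary balls. Split along the resulting disjoint spheres. The strata are planar, because $S^3$ contains neither a nonseparating sphere nor a projective plane. So each summand now has as spine a point, a sphere, three discs with a common boundary, or a special polyhedron with true vertices. The first three give standard spheres. The last is dual to a triangulation with one tetrahedron for each true vertex.

Each of these operations is a splitting along a small sphere, or changes a derived neighborhood by a homeomorphism that is linear on a small subdivision. There are a small number of them. This proves the claim and the theorem. \qed

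\section{Links in codimension at most four}\label{S:low}

We need a polynomial form of Smale's theorem \cite{Sm}. We use his vector fields, but replace their flows by volume functions in the manner of Geroch \cite{Ge}.

\begin{lem}\label{smale}
Let $k\le2$. A small manifold diffeomorphic to $S^k$ has a small diffeomorphism to the round sphere. Every small diffeomorphism of the round $S^k$ extends to a small diffeomorphism of the ball.
\end{lem}
\begin{proof}
For $k=1$ use arc length and linear interpolation. Let $k=2$. After removing a disc and adding a collar, we work with a small surface $Q$ that agrees with the unit square near its boundary.

Let $v$ be a small unit vector field on $Q$, equal to $\partial_x$ near $\partial Q$. Enlarge $Q$ by a flat collar. Call a curve admissible if it stays within $45^\circ$ of $v$. No admissible curve is closed, since a simple one would enclose a zero of $v$. Let $u_0(p)$ be the area of the set from which $p$ can be reached by an admissible curve. Choose $\epsi$, with $1/\epsi$ small, so that $v$ and the metric are nearly constant at scale $100\epsi$.

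Flowing for time $\epsi$ increases $u_0$ by at least $c\epsi^2$, even if both endpoints are then moved by $\epsi/100$. Mollify $u_0$ at that scale and average it along the flow for time $\epsi$. This gives a small function $u_1$ with $du_1(v)\ge c\epsi$. Multiply $u_1$ by a cutoff vanishing near the vertical sides, and add a large multiple of a function of $x$ that increases on their collars and is constant in between. After rescaling we have a small function $u$, equal to $0$ and $1$ on the vertical sides, with $du(v)>0$ and $1/du(v)$ small. Its level sets are arcs from bottom to top. Together with normalized arc length along them, $u$ gives a small diffeomorphism to the square.

A suitable $v$ exists. The curvature form of $Q$ has integral zero, so it has a small compactly supported primitive (see \cite[\S6.1]{KKM}). Correcting the Levi-Civita connection by this primitive makes it flat, and we take $v$ parallel. This proves the first assertion.

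For the second, compose with an isometry and a small isotopy so that the diffeomorphism $f$ is supported inside the standard square. Join the direction field of $f_*\partial_x$ to $\partial_x$ by interpolating angles. Choose functions $u$ as above at a small number of closely spaced times, with $x\circ f^{-1}$ and $x$ at the ends, and interpolate them. Complete them to coordinates as before, interpolating the second coordinate linearly at the two ends. This gives a small path of diffeomorphisms from $f^{-1}$ to the identity. Linear interpolation in a thin collar makes it constant near the boundary. The isotopy gives the extension.
\end{proof}

Let $Y$ be a closed small triangulated manifold. A \emph{$k$-smoothing} assigns to each simplex $\sigma$ of codimension $j\le k$ a small smooth $j$-manifold with corners $Y_\sigma$, which is a PL ball and has as faces the $Y_\tau$ with $\tau\supset\sigma$. If $\sigma$ has codimension $k+1$, these $Y_\tau$ fit together into a small smooth manifold $\Sigma_\sigma$, which is a PL sphere. To extend the smoothing it suffices to fill each $\Sigma_\sigma$ by a small smooth manifold which is a PL ball. A $k$-smoothing can be triangulated and completed by coning the remaining cells. By Lemma \ref{cones}, the result $Y^{[k]}$ is concordant to $Y$.

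\begin{prop}\label{codim4}
Every closed small triangulated manifold is concordant to one in which the simplices of codimension at most $4$ have links of bounded size.
\end{prop}
\begin{proof}
By Lemma \ref{smale} there is a $3$-smoothing whose cells, with corners rounded, have small diffeomorphisms to round balls. Call it \emph{standard}. By the same lemma and induction over cells, two standard smoothings of a triangulated $3$-manifold differ by a small diffeomorphism.

On the dual cell decomposition, a Pachner move or its inverse is a fixed modification in a neighborhood of a vertex or an edge. In a standard smoothing this neighborhood has a small diffeomorphism to a fixed model. Performing the move there gives a standard smoothing of the new triangulation. So Theorem \ref{pachner} joins each $3$-dimensional $\Sigma_\sigma$ to the round sphere by a chain of small diffeomorphisms, of small length. Glue their mapping cylinders end to end and cap off with a round ball. This gives a $4$-smoothing.

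Triangulate it with bounded degrees in each cell, and form $Y^{[4]}$. A simplex of $Y^{[4]}$ is the join of a simplex $\beta$, interior to some smooth cell, with cone points of a chain of larger cells. If $\beta$ is empty, its codimension is at least $5$. Otherwise it lies in boundedly many simplices, because each dual cell lies in boundedly many others.
\end{proof}

\section{Surgery over telescopes}\label{S:surgery}

\subsection{Telescopes}
For each $k=4i-1\le n$, take the mapping telescope of $b$ maps of degree two between $k$-spheres, $e_b\to\dots\to e_0$, and attach a disc to $e_0$. Let $E$ be the wedge of these contractible complexes. The number $b$ is small, and we increase it when needed. Collapsing the telescopes gives a map $E\to\bigvee S^{4i}$. Let $\zeta$ be the pullback of generators of the groups $\pi_{4i}(BSO)$.

An \emph{$E$-manifold} is a small smooth manifold with a small map to $E$ and a small stable isomorphism of its tangent bundle with the pullback of $\zeta$. Since $E$ is contractible, this determines a homotopy class of stable framings. That class need not have a small representative.

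For a moderate integer $a$, let $S^k(a)$ be the round sphere with its standard stable framing, mapped to the telescope by one bubble onto $\pm e_j$ for each nonzero binary digit of $a$. As an $E$-manifold, its framing is the standard one twisted by $a$ times a generator of $\pi_k(SO)$. By \cite{KM} there are constants $\omega$ and $\kappa\ne0$ such that $S^k(\omega a)$ bounds a framed manifold of signature $\kappa a$. Recall also that closed framed manifolds of positive dimension have signature zero, and that smooth and PL framed cobordism agree.

\subsection{Handles and fillings}
Let $P$ be an $E$-manifold of dimension $d$, and put $q=\lfloor d/2\rfloor$. Let $Z\supset P$ be a small triangulated mapping cylinder of $P\to E$.

\begin{lem}\label{handles}
There is an $E$-manifold $W$, obtained from $P\times[0,1]$ by attaching handles of index at most $q$ to the interior of $P\times1$, whose map to $E$ factors through a homotopy equivalence $W\to P\cup Z^{(q)}$. This equivalence has a small inverse and small homotopies.
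\end{lem}
\begin{proof}
Attach one handle for each simplex of $Z^{(q)}$ not in $P$, a dimension at a time. The attaching maps of the $(j+1)$-simplices give small maps of round $j$-spheres into the cobordism built so far. By (S2) we push them off the cores of the earlier handles and into the upper boundary, and then embed them disjointly, as $2j<d$. The simplices give small null-homotopies in $E$. By (S3) and (S4) these give the small framings along which we attach the handles.
\end{proof}

Taking $P$ empty and $d$ large, we get a thickening $U$ of $E$ of any large dimension. By (S2)--(S4), any $E$-manifold of dimension at most $n$ has a small embedding in $U$, or in $\partial U$, with a small normal framing that induces its $E$-structure.

\begin{prop}\label{fill}
Let $Y$ be a closed $E$-manifold of dimension $k\le n$ that bounds a framed PL manifold, of signature $s$ if $k\equiv3\bmod4$. Then $s$ is moderate. If $s$ is small or $k\not\equiv3\bmod4$, then $Y$ bounds an $E$-manifold.
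\end{prop}
\begin{proof}
Suppose first that the fundamental cycle of $Y$ bounds a small chain in $E$. Embed $Y$ in $U$ with odd codimension $m$. The collapse map $U/\partial U\to S^m$ is small and null-homotopic. Its cocycle is dual to $Y$, so it has a small primitive. Corollary \ref{sphere} gives a small null-homotopy, which we may take to be based. Smooth it and take a regular preimage. This is the required filling.

The fundamental cycle is homologous, by a small chain, to a cellular cycle in the evident cells of $E$. For $k>0$ there are no nonzero such cycles unless $k=4i-1$. For $k=0$ we use that $E$ is connected. In the remaining case the cycle is $\sum a_je_j$ with $a_j$ small, and it has moderate \emph{degree} $a=\sum2^ja_j$. Up to sign, the coefficients of its filling are $a$ and the numbers
\[2^{-j-1}\Bigl(a-\sum_{l\le j}2^la_l\Bigr).\]
So the filling is small if $a$ is.

In general put $a'=\lfloor a/\omega\rfloor$. Then $Y\sqcup S^k(-\omega a')$ has bounded degree, so it bounds an $E$-manifold. The signature $s-\kappa a'$ of that manifold is small. Hence $s$ is moderate, and $a$ is small if $s$ is.
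\end{proof}

\subsection{Surgery to a ball}

\begin{prop}\label{ball}
Let $5\le d\le n$. Suppose an $E$-manifold $\Sigma$ is PL homeomorphic to $S^{d-1}$, and its framing extends over the PL ball. Then $\Sigma$ bounds an $E$-manifold which is a PL ball.
\end{prop}
\begin{proof}
By Proposition \ref{fill}, $\Sigma$ bounds an $E$-manifold $P$. Add one of finitely many closed framed manifolds so that the union of $P$ with the ball is framed null-cobordant. Then the surgery obstruction of $P$ vanishes. It suffices to make $P$ contractible, by the PL Poincar\'e theorem. We follow \cite{KM} and \cite[Chapters 5, 6]{Wa}. Put $q=\lfloor d/2\rfloor$ and $\epsi=(-1)^q$.

Replace $P$ by the upper boundary of the cobordism $W$ in Lemma \ref{handles}. Now $P$ is $(q-1)$-connected. Call a small map from the round $S^q$ to $P$ \emph{good} if it has a small null-homotopy in $E$. Then $H_q(P)$ is generated by a small number $m$ of good spheres. These are the attaching maps of the $(q+1)$-simplices of $Z$, pushed into $P$, and for even $d$ the belt spheres of the $q$-handles. Small integer combinations of good spheres are good. Small loops in $P$ bound small discs, since this holds in $E$, hence in $W$, and discs can be pushed into $P$.

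\subsubsection*{The case $d=2q$}
Let $(\lambda,\mu)$ be the quadratic form on $H=H_q(P)$. Its values on the generators are small, so by Lemma \ref{linalg} it has a moderate matrix in a moderate basis. It has a Lagrangian $L$ with a moderate basis. For even $q$ this follows from Vaaler's theorem \cite{Va}: an integral form of rank $r$ with coefficients at most $R$ has a maximal totally isotropic subspace whose integer points have covolume at most $(C^rR)^r$. For odd $q$, symplectic Gram--Schmidt over $\mathbb Q$ gives a Lagrangian for $\lambda$ with moderate coordinates, by Cramer's rule. Lemma \ref{linalg} completes its integer points to a moderate symplectic basis. Since the Arf invariant vanishes, fixed changes of basis in blocks of rank at most four give a Lagrangian for $\mu$.

Write the basis vectors of $L$ as $v_a=\sum_{j=0}^l2^jv_{aj}$, for $1\le a\le r$, where each $v_{aj}$ is a combination of the generators with coefficients $0,\pm1$. Put $K=\ZZ^{r(l+1)}$ and $K'=\ZZ^{rl}$, and define
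\[f:K\to H,\quad fx=\sum x_{aj}v_{aj};\qquad D:K\to K',\quad(Dx)_{aj}=x_{a,j+1}-2x_{aj}.\]
Then $D$ is onto and $f$ maps $\ker D$ isomorphically to $L$. Also $D$ has a real right inverse $s$ of norm at most $1$, found by setting $x_{al}=0$ and solving downward.

Give $H\oplus K'\oplus K'^*$ the sum of our form and the hyperbolic form. We seek a small integral $h:K\to K'^*$ such that the image of $(f,D,h)$ is isotropic. An integral solution $h_0$ exists, because $D$ splits and the form vanishes on $L$. With $A=f^t\lambda f$ and $\pi=1-sD$, the equation over $\RR$ is
\[A+h^tD+\epsi D^th=0.\]
Since $\pi^tA\pi=0$, it has the small solution $h_1$ given by $h_1^t=-\pi^tAs-\frac12D^ts^tAs$. Any two solutions differ by $(\theta-\epsi\theta^t)D$ for a real matrix $\theta$. Adding such a term with $\theta$ integral preserves the condition on $\mu$ too. So rounding $\theta$ moves $h_0$ to within a small distance of $h_1$, and gives $h$.

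The map $(f,D)$ is split injective, so the image of $(f,D,h)$ is a Lagrangian. Take the connected sum of $P$ with $rl$ copies of $S^q\times S^q$. The standard basis of $K$ then gives good spheres. Immerse them generically and add a small number of kinks so that their stable normal framings destabilize. Their double points cancel algebraically. Remove all of them at once by the Whitney trick, using small discs and (S2)--(S4). Surgery on these spheres gives a contractible $E$-manifold.

\subsubsection*{The case $d=2q+1$}
Embed the $m$ good generators disjointly, with their framings. The $q$th homology of the boundary of their tubular neighborhood is a hyperbolic form. It contains the Lagrangian $F$ spanned by the meridians, and the Lagrangian $G$ of classes that die in the exterior. After surgery, $H_q$ is the quotient by $G$ and the longitudes. By tubing the spheres to meridians, which is a regular homotopy, we can add to the longitudes the meridians given by $\theta-\epsi\theta^t$, for any small integer matrix $\theta$.

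Over $\RR$, the Lagrangians $F$ and $G$ have a common Lagrangian complement. For even $q$ this requires a parity condition, which we arrange by adding a trivial sphere if necessary. So the determinant that measures finiteness of the quotient is a nonzero polynomial in $\theta$ of small degree. It is nonzero at some small integral $\theta$. Perform this surgery. Now $H=H_q(P)$ is finite, of moderate order, and is generated by the former meridians, which are good.

Embed these new generators, and let $\Lambda$ be their rational linking matrix. Its numerators and denominators are moderate. Surgery on them gives a group of order $|H|\,|\det\Lambda|$. The quadratic linking form of $H$ is presented by a moderate integer matrix $Q$ of the shape $\theta-\epsi\theta^t$ and of small rank. For even $q$ this follows from the classification of alternating forms on finite groups. For odd $q$, Nikulin's theorem \cite[Corollary 1.10.2]{Ni} gives a positive definite even lattice of rank at most $m+8$ with this discriminant form, and we take a reduced basis.

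Add trivial spheres to our collection and hyperbolic planes to $Q$. By Schanuel's lemma, a moderate change of basis then identifies the two surjections onto $H$. With the appropriate sign of $Q$, we have
\[\Lambda+\theta-\epsi\theta^t=Q^{-1}\]
for a moderate integer matrix $\theta$, and $|\det Q^{-1}|=1/|H|$.

Write $\theta=\sum_{j=0}^l2^j\theta_j$ with entries $0,\pm1$. Then $\theta=B_1J^{-1}B_2$. Here $B_1=(\theta_0,\dots,\theta_l)$, $B_2$ is the inclusion of the first block, and $J$ has identity blocks on the diagonal and $-2$ times the identity just below it. Add further trivial spheres, corresponding to variables $y,z$, and let $\Theta$ be the small matrix of the form
\[x^tB_1y+z^t(Jy-B_2x).\]
Tube the spheres so that their linking matrix is $(\Lambda\oplus0)+\Theta-\epsi\Theta^t$. Its $(y,z)$ block is unimodular, with Schur complement $\Lambda+\theta-\epsi\theta^t$. So surgery kills $H_q$, and the result is contractible.
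\end{proof}

\section{Pontryagin classes and classifying complexes}\label{S:models}

\begin{lem}\label{pont}
The real Pontryagin classes of a small triangulated manifold $M$ are represented by moderate cocycles.
\end{lem}
\begin{proof}
It suffices to treat the classes $L_i$. By doubling, passing to the orientation cover and multiplying by a circle, we may assume that $M$ is closed and oriented and that $m=\dim M-4i$ is odd and positive. Let $c$ be an integral $m$-cocycle. By Lemma \ref{bounded}, its class is pulled back from a fixed finite complex by a map which is simplicial on a subdivision with $|M|(2+\|c\|)^C$ simplices. On that fixed complex, some nonzero multiple $a$ of the class is induced by a PL map to $S^m$. By Thom's definition of $L_i$ \cite[\S20]{MS}, the number $a\langle L_i\cup c,[M]\rangle$ is the signature of a generic fiber of the composite. So it is moderate if $c$ is.

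By Lemma \ref{linalg}, the cocycles have a moderate integral basis. Hence $c\mapsto\langle L_i\cup c,[M]\rangle$ has moderate norm on real cocycles, and the dual of $L_i$ is a moderate cycle. This cycle is a cocycle on the dual cells. Lemma \ref{linalg}(a) converts it to a moderate simplicial cocycle.
\end{proof}

Fix a large bounded $N$. We need only degrees up to $N$, and we start with a larger value wherever an argument loses some degrees. Let $\Omega(X)$ denote the piecewise smooth forms on $X$, with norm $\|\alpha\|_\infty+\|d\alpha\|_\infty$. We identify cochains with their Whitney forms. Free graded commutative algebras are normed by their monomial bases.

A chain map of small norm is \emph{controlled} if, in degrees up to $N$, each cocycle of its mapping cone has a primitive that is larger by at most a small factor. Controlled maps satisfy the five lemma for exact sequences with splittings of small norm. They are closed under composition, and under direct sums with a small number of terms and uniform bounds. Restriction of forms to a subcomplex has such a splitting. Integration from forms to cochains is controlled, by the Poincar\'e lemma with bounds \cite{Ma}.

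\begin{lem}\label{extend}
Let $B$ be a small complex with a small number of small integral cocycles $y_j$, of degrees $k_j+1\ge3$. Let $Z\to B$ be a simplicial map from a small complex, with small integral cochains $u_j$ satisfying $\delta u_j=y_j$. Then these data extend to small data on a small complex $X\supset Z$, such that:
\begin{enumerate}[(a)]
\item the map from $X$ to the homotopy fiber of $(y_j):B\to\prod K(\ZZ,k_j+1)$ is $N$-connected;
\item the map $\Omega(B)\otimes\Lambda(u_j)\to\Omega(X)$, where $du_j=y_j$, is controlled.
\end{enumerate}
\end{lem}
\begin{proof}
First let $B$ be a point, so that $u_1,\dots,u_J$ are cocycles. After attaching the cylinder of Lemma \ref{bounded}, they are induced by simplicial maps $f_j:Z\to L_j$. Here $L_j$ is a fixed finite complex with one vertex and an $N$-connected map to $K(\ZZ,k_j)$.

Order the vertices of $Z$ and give each simplex coordinates $0\le t_1\le\dots\le t_r\le1$. Define $\rho_j:Z\to Z$ by applying to every coordinate the piecewise linear function which rises from $0$ to $1$ on $[(j-1)/J,j/J]$. It has a small homotopy to the identity. At any point, at most $\dim Z$ of the $\rho_j$ take a value which is not a vertex. So $(f_j\rho_j)$ maps $Z$ into the subcomplex $L\subset\prod L_j$ where at most $\dim Z+N+1$ coordinates differ from the base point.

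This $L$ is a union of a small number of products from a finite list, so it is small. Let $X$ be the mapping cylinder of a simplicial approximation to $Z\to L$. The small homotopies give the extensions of the $u_j$. Since $L$ contains the $(N+1)$-skeleton of the product, (a) holds. For (b), filter by the number of coordinates differing from the base point. The graded pieces are sums of maps from a finite list, and these are quasi-isomorphisms in our range.

For general $B$, proceed over its simplices $\sigma$ by dimension. Choose small integral primitives $a_j$ of the $y_j$ on $\sigma$. Then the $u_j-a_j$ are cocycles on the union of the part of $Z$ over $\sigma$ and the complex already built over $\partial\sigma$. Enlarge this union to $X_\sigma$ by the first case, and send the new vertices to a vertex of $\sigma$. Both conclusions hold for $X_\sigma\to\sigma$. They pass to $X=\bigcup X_\sigma$ by induction over the skeleta of $B$, using the gluing lemma for (a) and the five lemma for (b).
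\end{proof}

Let $\mathbf B$ be the $N$th Postnikov stage of $BSPL$ in the oriented case, and of $BPL$ in the unoriented case. Nonzero integral multiples $x_i$ of the Pontryagin classes give a map $\mathbf B\to\prod_{4i\le N}K(\ZZ,4i)$ whose fiber has finite homotopy groups. We take it to be a minimal fibration. A simplicial map to $\mathbf B$ is \emph{moderate} if the cocycles $x_i$ pull back to moderate ones. By Lemma \ref{pont} and rounding, a small manifold has a moderate map classifying its stable tangent bundle. Chains over $\mathbf B$ will have coefficients twisted by the orientation character.

\begin{prop}\label{model}
Let $Z\to\mathbf B$ be a moderate map from a small complex, and let $R$ be moderate. There is a small $X\supset Z$ and a moderate, $(n+2)$-connected extension $X\to\mathbf B$ with the following property. For each real $p$-chain $c$ in $Z$ with $0<p\le n+1$, $\|c\|\le R$ and $\partial c$ small, there is a moderate real chain $e$ in $X$ such that $c-\partial e$ is small.
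\end{prop}
\begin{proof}
We treat all the $x_i$ at once and drop the index $i$. Let $l$ be a small number, to be chosen large. On $Z$ put $z_j=\lfloor x/2^j\rfloor$ and
\[d_j=z_j-2z_{j+1}\ \ (0\le j<l),\qquad d_l=z_l,\qquad y_j=\delta z_j\ \ (1\le j\le l).\]
These binary digits and carries are bounded. With $y_0=y_{l+1}=0$ they satisfy
\[\delta d_j=y_j-2y_{j+1},\qquad x=\sum2^jd_j.\]
Apply Lemma \ref{extend} over a point to the cocycles $y_j$, obtaining $B\supset Z$. Apply it again, over $B$, to the $d_j$, obtaining $X_0\supset Z$. The map $(y_j)\mapsto(y_j-2y_{j+1})$ from $\ZZ^l$ to $\ZZ^{l+1}$ is injective with cokernel $\ZZ$. So the moderate cocycles $x=\sum2^jd_j$ give an $N$-connected map $X_0\to\prod K(\ZZ,4i)$. Moreover $\Lambda(y_j,d_j)\to\Omega(X_0)$ is controlled.

Put $w_j=-\sum_{r<j}2^{r-j}d_r$ and $\hat x=2^{-l}x$. Then
\[\delta w_j=y_j,\qquad d_j=w_j-2w_{j+1}\ \ (j<l),\qquad d_l=\hat x+w_l.\]
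This change of generators is bounded in both directions, and it splits off a contractible algebra. Hence $\Lambda(\hat x)\to\Omega(X_0)$ is controlled.

Let $X$ be the $N$-skeleton of the pullback of $\mathbf B$ to $X_0$, subdivided into a simplicial complex relative to $Z$. It is small. Over each simplex the fibration is a product with a fixed rationally acyclic fiber. So $\Lambda(\hat x)\to\Omega(X)$ is controlled in our range. In the unoriented case the twisted cohomology of the fiber vanishes, so the map from zero to the twisted forms is controlled.

By duality, the distance from $c$ to the boundaries is, up to a small factor, the largest value on $c$ of a cocycle $\alpha$ of norm one. We have $\alpha=\sum a_I\hat x^I+d\beta$ with $a_I$ and $\beta$ small. The sum is empty in the unoriented case. The term $\beta(\partial c)$ is small. Each monomial has positive degree, so $|\hat x^I(c)|$ is at most $2^{-l}$ times a moderate number independent of $l$. Choose $l$ to make this at most $1$. Then the distance is small, and Lemma \ref{linalg} lets us take $e$ moderate.
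\end{proof}

We write $\xi$ for the stable PL bundle that $X$ carries in our range of dimensions. A \emph{$\xi$-structure} on a map $g:M\to X$ is a stable isomorphism $\ph:\tau_M\cong g^*\xi$. By the Pontryagin--Thom construction, the bordism class of $(M,g,\ph)$ over any subcomplex containing $g(M)$ depends only on the fiber homotopy class of $\ph$.

\section{Construction of the filling}\label{S:proof}

\subsection{Smoothing a slice}

\begin{prop}\label{slice}
Let $M$ be a closed small $n$-manifold, $X\to\mathbf B$ a moderate map from a small complex, and $g:M\to X$ a simplicial map with a $\xi$-structure $\ph$. Let $Y\times D^p$ be a codimension-zero subcomplex of a small subdivision of $M$, where $Y$ is closed and each component is mapped into a simplex. Then $Y$ is concordant to an $E$-manifold $Y'$, and there is a $\xi$-structure $\ph'$, fiber homotopic to $\ph$, that induces on $Y$ the framing of $Y'$.
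\end{prop}
\begin{proof}
By Proposition \ref{codim4} we may assume that the dual cells of $Y$ of dimension at most $4$ have boundedly many types. Choose a $4$-smoothing made from finitely many models. Given a $k$-smoothing, let $Q_k$ be the smooth manifold formed by the handles $\sigma\times Y_\sigma$ of index at most $k$. It is a regular neighborhood of the dual $k$-skeleton in $Y^{[k]}\cong Y$.

We construct, by induction on $k$, a $k$-smoothing, an $E$-structure on $Q_k$, and a structure $\ph_k$ fiber homotopic to $\ph$ which induces the same framing on $Q_k$.

\subsubsection*{Extending over the $k$-cells}
The framing of each $\Sigma_\sigma$ extends over the PL ball, since it comes from $\ph_{k-1}$. For $k\ge5$ apply Proposition \ref{ball}. For $k\le3$ use the constant map to $E$ and framings from a finite list; here $\pi_*(O)=\pi_*(PL)$.

For $k=4$, the structure on $\Sigma_\sigma$ comes from a finite list, apart from bubbles into the telescope that are inserted below. Their total degree is bounded, because the framing extends. So their sum is homologous to a bounded multiple of $e_0$ by a small chain, as in Proposition \ref{fill}. Move the map across the cells of this chain, and cancel opposite bubbles along disjoint arcs. This small homotopy reduces the extension problem to finitely many cases.

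\subsubsection*{Matching the framings}
The new framing of $Q_k$ differs from that of $\ph_{k-1}$ by a cellular cochain $d$ with values in $\pi_k(PL)$. For $k\ge 5$, each element of this group is realized by a framed smooth manifold PL homeomorphic to $S^k$ \cite{HM}. Connected sum with it changes the value of $d$ on a cell by that element. For $k\le4$ we simply change the framing on the cell. If $k\not\equiv3\bmod4$ the group is finite, so we can remove $d$ and take $\ph_k=\ph_{k-1}$.

If $k=4i-1$, the image of $\pi_k(SO)$ has finite index in $\pi_k(PL)$. Using also the spheres $S^k(a)$, we can remove $d$ provided it is moderate. We now arrange this.

By a concordance along $Y\times\partial D^p$, retriangulate $M$ so that it contains $Q=Q_k\times D^p$. Both $\tau_M$ and $g^*\xi$ are trivialized over $Q$, the first by the $E$-structure. Their relative classes $p_i$ in $H^{k+1}(M,Q;\RR)$ differ by a fixed nonzero multiple of $\delta[d]$. The relative class of $g^*\xi$ is pulled back from $X$, and so is moderate.

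For $\tau_M$, embed $Q\times D^a$ in $\partial U$ with codimension zero, where $U$ is the thickening of $E$. Form the manifold
\[M^+=(M\times D^{a+1})\cup_{Q\times D^a}U.\]
It has a small triangulation by (S1) and Lemma \ref{cones}. Since $U$ is contractible, $H^{k+1}(M^+)=H^{k+1}(M,Q)$, and $p_i(M^+)$ is the relative class in question. It is moderate by Lemmas \ref{pont} and \ref{linalg}.

So $\delta[d]$ has a moderate representative. By Lemma \ref{linalg} and exactness, $d$ is the sum of a moderate cochain, a coboundary, and the restriction of a real cocycle on $M$. Integral coboundaries may be discarded, as they only change the homotopy between the framings on $Q_{k-1}$.

The space $\Omega(G/PL)$ is rationally a product of Eilenberg--MacLane spaces, and its map to $PL$ is a rational isomorphism on $\pi_k$. So there is a fixed map from the $(n+1)$-skeleton of $K(\ZZ,k)$ through $\Omega(G/PL)$ to $PL$, taking the generator to an element $\beta\in\pi_k(PL)$ of infinite order. An integral $k$-cocycle $a$ on $M$ thus gives a change of $\ph_{k-1}$ that preserves its fiber homotopy class. This change is trivial on $Q_{k-1}$ and adds $\beta a$ to $d$. By Lemma \ref{linalg}, every real cocycle is within moderate distance of an integral one. So a suitable $a$ makes $d$ moderate, and it defines $\ph_k$.

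At the end of the induction, take $Y'=Q_{\dim Y}$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We may assume $n\ge1$. We construct, for $p=n,n-1,\dots,0$, a closed small manifold $M_p$ with these properties:
\begin{enumerate}[(i)]
\item $M_p$ is joined to $M$ by a small cobordism, oriented in the oriented case;
\item $M_p$ has a simplicial map $g$ to the $p$-skeleton of a small complex $X$ with a moderate map to $\mathbf B$, and a $\xi$-structure which is null-bordant over $X^{(p)}$.
\end{enumerate}
The null-bordism in (ii) may have any size. The complex $X$ is enlarged boundedly many times.

\subsubsection*{The first step}
Apply Proposition \ref{model} to a moderate classifying map of $M$, obtaining $X\supset M$. Since $M$ is null-cobordant and $X\to\mathbf B$ is $(n+2)$-connected, $M$ is null-bordant over $X^{(n+1)}$. Let $c$ be the fundamental chain of a null-bordism. We may change $c$ by any integral boundary. We may also change it by a fixed multiple of any integral cycle, since such multiples are represented by closed manifolds with $\xi$-structure. So by Lemma \ref{linalg} we may take $c$ moderate.

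Enlarge $X$ by Proposition \ref{model} and round. Now we may take $c$ small. Let $M_n$ be the disjoint union of $M$ with copies of the boundaries of the $(n+1)$-simplices, with multiplicities $-c$. Then (i) holds. The corresponding null-bordism of $M_n$ has degree zero over each $(n+1)$-simplex. Surgery on pairs of preimages of their centers pushes it into $X^{(n)}$, which gives (ii).

\subsubsection*{From $p$ to $p-1$}
Let $p\ge1$. For each $p$-simplex $\tau$ of $X$, the preimage of a smaller concentric simplex is a product $Y_\tau\times D^p$. Apply Proposition \ref{slice} to $Y=\bigsqcup Y_\tau$ and use the new structure $\ph'$. Property (ii) still holds. By transversality, each $E$-manifold $Y'_\tau$ bounds a framed PL manifold.

Suppose $k=n-p\equiv3\bmod4$, and let $s_\tau$ be the signature of such a filling. The chain $s=\sum s_\tau\tau$ is moderate by Proposition \ref{fill}. We claim that $\partial s$ is small. For a $(p-1)$-simplex $\rho$, the preimage of its dual cone in $X^{(p)}$ is a small framed manifold whose boundary is the union of the $Y_\tau$ with $\tau\supset\rho$. Capping it off gives a closed framed manifold, of signature zero. So the coefficient of $\rho$ in $\partial s$ is, up to sign, the signature of a small manifold.

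Enlarge $X$ by Proposition \ref{model} and round. We obtain a moderate integral $(p+1)$-chain $e$ such that $s-\kappa\,\partial e$ is small. Add to $M_p$ the manifolds $\partial\rho\times S^k(-\omega e_\rho)$, for all $(p+1)$-simplices $\rho$. They have small fillings, and they are null-bordant over $X^{(p)}$. So (i) and (ii) are preserved. Each $Y'_\tau$ gains some twisted spheres, and now all the $s_\tau$ are small.

For every $k$, Proposition \ref{fill} now shows that $Y'_\tau$ bounds an $E$-manifold. Together with the concordance, this gives a small triangulated filling $P_\tau$ of $Y_\tau$ over which its framing extends. Attach the $P_\tau\times D^p$ to $M_p\times[0,1]$. This is a small cobordism over $X^{(p)}$. Its other end $M'$ misses the centers of the $p$-simplices. After radial projection and a small subdivision, $M'$ maps simplicially to $X^{(p-1)}$.

The manifold $M'$ is null-bordant over $X^{(p)}$. In a null-bordism, the preimage of the center of $\tau$ is a closed framed manifold of positive dimension. Framed cobordism groups in positive dimensions are finite, so its negative is represented by a manifold $Z_\tau$ from a fixed finite list. Then
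\[M_{p-1}=M'\sqcup\bigsqcup_\tau\partial\tau\times Z_\tau\]
satisfies (i) and (ii).

\subsubsection*{The last step}
The manifold $M_0$ is framed and framed null-cobordant. By Proposition \ref{slice} with $p=0$, it is concordant to an $E$-manifold $Y'$ which bounds a framed manifold. If $n\equiv3\bmod4$, the signature of that filling is moderate, and we add a sphere $S^n(\omega a)$ to make it bounded. Proposition \ref{fill} gives a small filling, and we cone off the added sphere.

Triangulate this filling and glue it to the boundedly many cobordisms constructed above, using Lemma \ref{cones} to match triangulations. The result is a small triangulated manifold with boundary $M$, oriented in the oriented case. \qed

\begin{thebibliography}{99}
\bibitem{AB} K.~Adiprasito and B.~Benedetti, \emph{Subdivisions, shellability, and collapsibility of products}, Combinatorica 37 (2017).
\bibitem{Br} M.~Brown, \emph{A short short proof of the Cartwright--Littlewood theorem}, Proc. Amer. Math. Soc. 65 (1977).
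\bibitem{CDMW} G.~Chambers, D.~Dotterrer, F.~Manin and S.~Weinberger, \emph{Quantitative null-cobordism}, J. Amer. Math. Soc. 31 (2018).
\bibitem{CT} F.~Costantino and D.~Thurston, \emph{3-manifolds efficiently bound 4-manifolds}, J. Topol. 1 (2008).
\bibitem{FK} M.~Freedman and V.~Krushkal, \emph{Geometric complexity of embeddings in $\RR^d$}, Geom. Funct. Anal. 24 (2014).
\bibitem{Ge} R.~Geroch, \emph{Domain of dependence}, J. Math. Phys. 11 (1970).
\bibitem{Gr} M.~Gromov, \emph{Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, Functional Analysis on the Eve of the 21st Century II, Birkh\"auser, 1996.
\bibitem{Gu} L.~Guillou, \emph{Th\'eor\`eme de translation plane de Brouwer et g\'en\'eralisations du th\'eor\`eme de Poincar\'e--Birkhoff}, Topology 33 (1994).
\bibitem{HM} M.~Hirsch and B.~Mazur, \emph{Smoothings of Piecewise Linear Manifolds}, Princeton, 1974.
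\bibitem{JR} W.~Jaco and J.~H.~Rubinstein, \emph{0-efficient triangulations of 3-manifolds}, J. Differential Geom. 65 (2003).
\bibitem{JT} W.~Jaco and J.~Tollefson, \emph{Algorithms for the complete decomposition of a closed 3-manifold}, Illinois J. Math. 39 (1995).
\bibitem{KP} T.~Kalelkar and A.~Phanse, \emph{An upper bound on Pachner moves relating geometric triangulations}, Discrete Comput. Geom. 66 (2021).
\bibitem{KB} R.~Kannan and A.~Bachem, \emph{Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix}, SIAM J. Comput. 8 (1979).
\bibitem{KM} M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).
\bibitem{Ki} S.~King, \emph{How to make a triangulation of $S^3$ polytopal}, Trans. Amer. Math. Soc. 356 (2004).
\bibitem{KKM} R.~Komendarczyk, R.~Koytcheff and F.~Manin, \emph{Milnor invariants and thickness of spherical links}, arXiv:2509.02883.
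\bibitem{Lim} G.~Lim, \emph{Quantitative asphericalization and Gromov's linear bordism problem}, arXiv:2609.25116.
\bibitem{Ma} F.~Manin, \emph{Plato's cave and differential forms}, Geom. Topol. 23 (2019).
\bibitem{MW} F.~Manin and S.~Weinberger, \emph{Quantitative PL bordism}, arXiv:2311.16389.
\bibitem{Mat} S.~Matveev, \emph{Algorithmic Topology and Classification of 3-Manifolds}, Springer, 2003.
\bibitem{Mi} A.~Mijatovi\'c, \emph{Simplifying triangulations of $S^3$}, Pacific J. Math. 208 (2003).
\bibitem{MS} J.~Milnor and J.~Stasheff, \emph{Characteristic Classes}, Princeton, 1974.
\bibitem{Ni} V.~Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR-Izv. 14 (1980).
\bibitem{Sm} S.~Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959).
\bibitem{Va} J.~Vaaler, \emph{Small zeros of quadratic forms over number fields}, Trans. Amer. Math. Soc. 302 (1987).
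\bibitem{Wa} C.~T.~C.~Wall, \emph{Surgery on Compact Manifolds}, Academic Press, 1970.
\bibitem{YC} Y.~Yomdin and G.~Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Springer, 2004.
\end{thebibliography}
\end{document}
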